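\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FS}{\mathcal{FS}}
\newcommand{\FF}{\mathcal{FF}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Basis}{\mathrm{Basis}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}
\title[First-order properties of free splitting and free factor graphs]{Deciding first-order properties of\\ free splitting and free factor graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the first-order theory of a free group with a predicate for its bases is decidable. Hence so are the theories of the free splitting graph and the free factor graph. In particular, their finite induced subgraphs can be recognized.
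\end{abstract}

\maketitle

Fix $n\ge2$, and let $F_n$ be the free group on $a_1,\dots,a_n$. Two graphs do for $\Out(F_n)$ what the curve graph does for a mapping class group. The vertices of the \emph{free splitting graph} $\FS_n$ are the one-edge free splittings of $F_n$, up to conjugacy, and two are adjacent when they have a common two-edge refinement. This is also the disjointness graph of essential spheres in $\#_n(S^1\times S^2)$. The vertices of the \emph{free factor graph} $\FF_n$ are the conjugacy classes of nontrivial proper free factors, and its edges record inclusion.

Aougab--Biringer--Gaster \cite{ABG} gave an algorithm that recognizes the finite induced subgraphs of a curve graph, which amounts to deciding its existential theory. For $\FS_n$ and $\FF_n$ we decide statements with any number of quantifier alternations.

\begin{theorem}\label{main}
There is an algorithm which takes $n$ and a first-order sentence about $\FS_n$ or $\FF_n$, possibly naming particular vertices, and decides whether the sentence is true.
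\end{theorem}

\begin{corollary}
One can decide whether a given finite graph is an induced subgraph of $\FS_n$, or of $\FF_n$, and whether a given finite metric space embeds isometrically in the vertex set of either.
\end{corollary}

These results come from a theorem about the group itself. Let $\Basis(x_1,\dots,x_n)$ be the predicate saying that $x_1,\dots,x_n$ is a basis of $F_n$.

\begin{theorem}\label{basis}
The first-order theory of $(F_n;\,\cdot\,,{}^{-1},a_1,\dots,a_n,\Basis)$ is decidable, uniformly in $n$.
\end{theorem}

Here is the reduction. If $F_n=A*\langle t\rangle$, the elements that complete a basis of $A$ to a basis of $F_n$ form the set $At^{\pm1}A$. Normal forms show that $u\in A$ exactly when $ut$, $u^2t$ and $tu$ all lie in this set. Taking intersections, we can define membership in $\langle x_1,\dots,x_k\rangle$ from a basis $x_1,\dots,x_n$. Inclusion and conjugacy of free factors are then definable, so $\FF_n$ is interpretable. A one-edge free splitting is determined by the conjugacy classes of its vertex groups. Two such splittings are adjacent when, in some basis, they are the two collapses of one of finitely many standard two-edge splittings. So $\FS_n$ is interpretable too, and Theorem \ref{main} follows.

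Without the predicate, the question answered by Theorem \ref{basis} is Tarski's decidability problem. Makanin \cite{Mak} showed how to solve equations in $F_n$. The full theory was analyzed by Kharlampovich--Myasnikov \cite{KM1} and Sela \cite{Sela}, and its decidability is a theorem of \cite{KM1}. We use none of these results. In rank two the predicate is definable by Nielsen's commutator criterion, which Silva--Weil \cite{SW} used for algorithmic purposes. For $n\ge3$ it is not definable \cite{KM2}, so results about the pure group do not reach the graphs above. As for the graphs, Disarlo--Koberda--de la Nuez Gonz\'alez \cite{DKN} developed the model theory of curve graphs, and Mohammadi Khangheshlaghi--Tent \cite{MT} studied the free factor complex in rank two. We have not found a decision procedure in the literature even for the existential theory of $\FS_n$ or $\FF_n$ when $n\ge3$.

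The algorithm of \cite{ABG} rests on a computable bound for the complexity of a simplest realization of a graph. We prove a bound of this kind for every formula. Write $|\bar p|$ for the total length of a tuple of words.

\begin{quote}
($\star$) \it From $n$ and a formula $\theta(\bar y,\bar p)$ in the language of Theorem \ref{basis} one can compute a constant $C$ such that, whenever $\theta(\bar y,\bar p)$ has a solution $\bar y$, it has one with $|\bar y|\le C(1+|\bar p|)$.\rm
\end{quote}

Given ($\star$), each quantifier can be replaced by a finite search, and bases are recognized by folding. This proves Theorem \ref{basis}. For pure groups, linear bounds of this type and their consequences for decidability are studied in \cite{EB}. Our constant comes from a proof search, and we obtain no estimate for it.

If ($\star$) fails, there is a nonstandard free group in which some shortest solution is infinitely longer than its parameters. In \S\ref{words} we let such a group act on an $\R$-tree and single out its \emph{convex} subgroups, which are those closed under taking subwords. We will show that they are all elementary substructures, by induction on the number of quantifier alternations. The inductive step only asks for an isomorphism between two convex subgroups that preserves bases and shortens a given tuple. In \S\ref{markings} we give a local criterion for preserving bases, and in \S\ref{pfsec} we construct the isomorphism. The plan owes much to the shortening argument of Rips--Sela \cite{RS}, and to Makanin's idea of shortening a solution when a combinatorial state repeats.

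\section{Words of infinite length}\label{words}

Let ZC be Zermelo set theory with choice. Its axioms are recursively enumerable, it proves the standard facts about finite graphs and free groups, and it has a model whose integers are the true ones. Fix a $\mathfrak c^+$-saturated model $M$ of ZC, where $\mathfrak c$ is the cardinality of $\R$. Objects of $M$ are called \emph{internal}, and the word \emph{finite} keeps its ordinary meaning.

Let $F$ be the free group on $a_1,\dots,a_n$ as constructed in $M$. Its elements are reduced words whose lengths may be infinite integers; compare \cite{MN}. Words, graphs, bases and free factors are internal. We write $\langle\bar x\rangle$ for the smallest internal subgroup containing $\bar x$, and say that $\bar x$ \emph{spans} it. The word \emph{generate} has its ordinary meaning.

Fix an infinite integer $\lambda$. An integer is \emph{bounded} if it is $O(\lambda)$, \emph{small} if it is $o(\lambda)$, and \emph{long} if it is bounded but not small. We apply these adjectives to words, paths and graphs according to their number of letters or edges, written $|\cdot|$. We write $\mu\gg\nu$ for $\nu=o(\mu)$. By saturation, any $\mathfrak c$ small integers have a small upper bound, and for each small $\nu$ there is a small $\mu\gg\nu$. We also use \emph{overspill}: an internal property holds for all sufficiently large small integers if and only if it holds for all sufficiently short long ones.

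\subsection{Arcs and their supports}
Let $U$ and $V$ be the groups of bounded and of small words. The standard part of $|u^{-1}u'|/\lambda$ makes $T=U/V$ an $\R$-tree. The group $U$ acts transitively on $T$, and $V$ is the stabilizer of the base point $o$.

An \emph{arc} is an oriented nondegenerate segment of $T$. It is represented by a long word, well defined up to multiplication by $V$ on both sides. Arcs in the same $U$-orbit are \emph{congruent}. Equivalently, their words agree after small ends are trimmed. By overspill, two arcs are congruent if they become so after arbitrarily little is trimmed from their ends. An \emph{overlap} of an arc $I$ is an element $g\in U$ for which $I\cap gI$ is nondegenerate.

A \emph{germ} is a germ of arcs at their common initial point, and those arcs are its \emph{initial arcs}. The germs of an arc are the germs of its subarcs, in both directions. An \emph{occurrence} of a germ $d$ is a germ congruent to $d$. By compactness, if every germ of $I$ has an initial arc in a family closed under subarcs and reversal, then $I$ is a finite concatenation of members of the family.

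An arc is \emph{periodic} if one of its words has a small period, and a germ is periodic if one of its initial arcs is. A nonperiodic arc or germ has trivial stabilizer. The stabilizer of a periodic germ at $o$ lies in $\langle z\rangle$ for some $z\in V$.

Our graphs have edges labelled by letters, finite rank, and finitely many leaves. So they have finitely many \emph{natural edges}, the closures of the components left after removing the vertices of valence other than two. We sometimes declare finitely many further vertices natural. A path is \emph{legal} if its label is reduced. We use Stallings folds \cite{Sta} freely, and write $\Gamma_A$ for the folded core graph of a subgroup $A$.

Recall that free factors are malnormal, closed under roots and closed under intersection. Chains of free factors, or of free factor systems, have length bounded in terms of $n$. A subgroup \emph{fills} $A$ if it lies in no proper free factor of $A$. In that case its core maps onto $\Gamma_A$, since a proper subgraph carries only proper free factors.

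Call a nontrivial free factor $A$ \emph{small} if it is conjugate in $U$ to one with a basis in $V$. Its minimal subtree then determines a closed subtree $T_A\subset T$, on which $A\cap U$ is transitive. If $o\in T_A$, then $A$ itself has a basis in $V$.

\begin{lemma}\label{product}
Let $\Gamma,\Gamma'$ be small folded graphs whose fundamental groups are free factors. Every bounded legal path in their fibre product has small image.
\end{lemma}

\begin{proof}
The image has at most two leaves, and rank at most $n$ because its fundamental group is a free factor. If it is not small, the path therefore has a long embedded subpath, say with label $w$. We show that $w$ visits some pair of vertices twice.

We use the critical factorization theorem of C\'esari--Vincent and Duval \cite[Ch.~8]{Lot}. It says that a word $u$ with least period $\pi$ can be cut as $u_1u_2$ so that every nonempty word which is suffix-comparable with $u_1$ and prefix-comparable with $u_2$ has length at least $\pi$. So if two readings of $u$ in a graph reach the cut in the same oriented natural edge, they do so at the same vertex or at vertices at least $\pi$ apart.

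Suppose first that $w$ has a long subword $z^N$, with $z$ small and not a proper power. For $u=z^2$, the cut can be at only $O(1+|\Gamma|/|z|)=o(N)$ vertices of $\Gamma$. So a power of a cyclic permutation of $z$ closes up. Free factors are closed under roots, so the path in $\Gamma$ has period $|z|$. The same holds in $\Gamma'$, and we are done.

Otherwise, replace $w$ by a long subword meeting as few natural edges of the two graphs as possible. It crosses each of these edges infinitely often. Let $\pi$ be the largest of their least periods, and let $e$ be the longest among those with least period $\pi$. We choose infinitely many copies in $w$ of a word $u$ with least period $\pi$. If $|e|\le10\pi$, let $u$ be the label of $e$ and take all its copies. If $|e|>10\pi$, let $u$ be a subword of $e$ of length $3\pi$. Take the last copy of $u$ in each maximal subword of period $\pi$ that contains $u$ and ends in the interior of $w$. These subwords are small, so there are infinitely many.

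In either graph, the cut of a chosen copy is within $20\pi$ of a natural vertex. For otherwise the copy lies deep inside a natural edge, whose least period must then be $\pi$. In the first case that edge would be longer than $e$, and in the second the copy would not be the last. So the cuts occupy only finitely many pairs of vertices, and two coincide.
\end{proof}

\begin{corollary}\label{support}
For each arc $I$ there is a least small free factor $A=\supp I$ with $I\subset T_A$. It contains every overlap of $I$, and it is also the support of some arc in the interior of $I$.
\end{corollary}

\begin{proof}
We have $T=T_F$. If $I\subset T_A\cap T_{A'}$, the lemma gives a small $A''\le A\cap A'$ with $I\subset T_{A''}$. So a choice of least rank is contained in all others. If $g$ is an overlap, the same argument gives $A\cap gAg^{-1}\ne1$, whence $g\in A$. Finally, the supports of arcs exhausting the interior of $I$ stabilize, and the trees $T_A$ are closed.
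\end{proof}

The \emph{support} of a germ is the common support of its short initial arcs.

\subsection{Convex subgroups}
A subgroup $W$ with $V\le W\le U$ is \emph{convex} if $Wo$ is a subtree of $T$. The translates of arcs and germs of $Wo$ are called $W$-arcs and $W$-germs. The \emph{convex hull} of a tuple of bounded words is the group generated by $V$ and their subwords. Its arcs are the finite concatenations of translates of subarcs of these words. The result behind ($\star$) is the following.

\begin{theorem}\label{elementary}
Every convex subgroup, with the predicate $\Basis$ inherited from $F$, is an elementary substructure of $F$.
\end{theorem}

We will build maps between convex subgroups one arc at a time. A \emph{correction} on $W$ assigns an element $c(I)\in U$ to each $W$-arc so that
\[
c(gI)=g\,c(I)\,g^{-1},\qquad c(\bar I)=c(I)^{-1},\qquad c(I_1I_2)=c(I_1)c(I_2).
\]
Here $g\in U$, $\bar I$ is the reverse of $I$, and $I_1I_2$ is a subdivided arc. It is enough to define $c$, subject to these rules, on a \emph{generating family}: a family closed under subarcs, reversal and translation whose finite concatenations give all $W$-arcs. Put $c=1$ on degenerate segments. Then
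\[
f(u)=c([o,uo])\,u
\]
is a homomorphism $W\to U$ that fixes $V$ pointwise. For $I=[a,b]$, let $f(I)$ be the path $x\mapsto c([a,x])x$. We call $f$ \emph{straight} if it is an isomorphism onto a convex group and each $f(I)$ is a homeomorphism onto an arc. In that case $f(I)$ and $f(I')$ are congruent exactly when $I$ and $I'$ are.

\begin{lemma}\label{straight}
Suppose that $c$ is trivial on periodic arcs. Suppose also that, for $I,I'$ in a generating family, $f(I)$ is a homeomorphism onto an arc, and $f(I),f(I')$ are congruent only if $I,I'$ are. Then $f$ is straight.
\end{lemma}

\begin{proof}
A locally injective path in a tree is injective, so it suffices to show that distinct germs at $o$ have distinct images. Suppose $f(I)=f(I')$ for short arcs starting at $o$. Then $I'=vI$ for some $v\in V$, and $v$ fixes $f(I)$. If $v\ne1$, then $f(I)$ is periodic, so its first half is congruent to its translates along $f(I)$ by arbitrarily short distances. By hypothesis an initial arc of $I$ has the same property, and by overspill it is periodic. Then $f$ does not move the germs of $I$ and $I'$, so they are equal.
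\end{proof}

\section{Markings and bases}\label{markings}

Checking that a tuple is a basis can take infinitely many folds, so an isomorphism of convex groups need not respect it. In this section we locate the difficulty at certain germs.

A \emph{marking} of a subgroup $B$ of finite rank is a connected graph $\Gamma$ whose labels identify $\pi_1\Gamma$ with $B$, and in which at least two different letters leave each vertex. A marking has no leaves, and its natural edges are legal. A \emph{fold} of $\Gamma$ is the result of a sequence of Stallings folds, and is again a marking. Each Stallings fold removes one edge, and the process ends at $\Gamma_B$.

The \emph{small components} of $\Gamma$ are the components of the union of its natural vertices and its small natural edges. If $\Gamma$ is long, they have smaller rank than $B$. A \emph{shrinking sequence} is a sequence $\Gamma_t$, $t=1,2,\dots$, of successive long folds for which the standard part of $|\Gamma_t|/\lambda$ tends to $0$. These exist whenever $\Gamma$ is long and $\Gamma_B$ is small.

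The universal cover $\tilde\Gamma$ maps to the Cayley tree. The \emph{arcs of $\Gamma$} are the arcs in $T$ traced by subpaths of natural edges in the bounded part of $\tilde\Gamma$. By bounded cancellation \cite{Coo}, \cite[Lem 3.1]{BFH}, the image of a geodesic of $\tilde\Gamma$ stays within $|\Gamma|$ of the geodesic joining the images of its ends. This only needs the labelling to be $\pi_1$-injective, and it has two consequences.
\begin{itemize}
\item[(B1)] Two paths in $\tilde\Gamma$ that trace the same arc agree, apart from pieces at the ends whose images have length at most $|\Gamma|+o(\lambda)$.
\item[(B2)] If the label of a geodesic in $\tilde\Gamma$ reduces to a word of length $\ell$, then its legal subpaths have length at most $\ell+2|\Gamma|$.
\end{itemize}
Let $J$ be an arc of $\Gamma$ starting at the base point, and let $J_i$ be the prefix of length $i$ of its word. By (B1), each overlap of $J$ that lies in $B$ is eventually \emph{folded} along a shrinking sequence: it is the label of a loop $J_iJ_j^{-1}$ in $\Gamma_t$.

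Let $W$ be convex. A \emph{$W$-path} is a finite concatenation of legal paths with labels in $W$. A \emph{$W$-marking} is a marking whose natural edges are $W$-paths. Its folds are also $W$-markings, since each new natural edge is covered by finitely many pieces of old ones. Fix a base vertex and lift it to $1$. Let $H_W(\Gamma)$ be the group of labels of $W$-loops there, and let $H_0(\Gamma)$ be the subgroup coming from loops that cross finitely many natural edges, counted with multiplicity.

A subgroup $E\le W$ is \emph{closed for} a free factor $A$ if either $A$ has no basis in $E$, or $A\cap W\subset E$. It is \emph{$r$-closed} if it is closed for all free factors of rank less than $r$. The next proof follows Stallings' proof of Grushko's theorem.

\begin{lemma}\label{fold}
Let $\Gamma'$ be a long fold of a $W$-marking $\Gamma$. Suppose $E\supset H_0(\Gamma)$ is closed for all free factors conjugate into small components of $\Gamma'$. Then $E\supset H_W(\Gamma')$.
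\end{lemma}

\begin{proof}
Mark one edge in the middle of each long natural edge of $\Gamma'$, and mark the finitely many preimages of these in $\Gamma$. We fold $\Gamma$ onto $\Gamma'$ by alternating two moves, keeping $H_0$ inside $E$.

First, fold each component $\Lambda$ of the unmarked part until it immerses in $\Gamma'$. A $W$-loop in the result differs from the image of an old $H_0$-loop by finitely many $W$-loops in the folded components. Transported to the base vertex, each $\pi_1\Lambda$ has a basis in $E$. By closedness, $E$ contains $H_W$ of the new graph.

Second, if the new graph is not $\Gamma'$, then two marked edges can be folded together. This does not change $H_0$, and it lowers the number of marked edges. So the process ends after finitely many rounds, with a move of the first kind.
\end{proof}

We say that $\Gamma$ \emph{carries} a germ $d$ if $\Gamma$ is a long marking of $\supp d$ and $d$ is a germ of an arc of $\Gamma$. A germ is \emph{simple} if some marking carries it. If $\Gamma$ carries $d$, then so does every long fold of $\Gamma$, since small components have smaller rank.

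\begin{lemma}\label{cover}
Let $\Gamma$ carry $d$, and let $J$ be an arc of $\Gamma$ with support $B=\supp d$.
\begin{enumerate}
\item In any shrinking sequence, $J$ covers $\Gamma_t$ for all large $t$.
\item The interior of $J$ contains infinitely many occurrences of $d$.
\item Finitely many overlaps of $J$ span a subgroup that fills $B$.
\item The germ $d$ is not periodic.
\end{enumerate}
\end{lemma}

\begin{proof}
The fundamental groups of the images of $J$ in the $\Gamma_t$ form an increasing chain of free factors, which stabilizes at some $C$. Folding any late image completely gives the same graph. It has at most $|\Gamma_t|$ edges for every $t$, so it is small. Thus $C$ is small and $J\subset T_C$. Hence $C=B$, which proves (1).

Since $\Gamma_t$ carries $d$, it follows that $J$ contains an occurrence of $d$. By Corollary \ref{support} there is one in its interior. Repeating this for short initial arcs of that occurrence proves (2).

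For (3), the chain condition gives finitely many overlaps that fill a free factor $C\le B$ containing all the overlaps. The graph $\Gamma_C$ is bounded. Two occurrences of $d$ pointing the same way along $J$ give an overlap whose axis contains the first of them, so this occurrence lies over $\Gamma_C$. Each of its initial arcs contains another occurrence in the same $C$-orbit, and so cannot lie in one long natural edge. The occurrence therefore lies over a small component of $\Gamma_C$, and $B\le C$.

Finally, suppose $J$ were a periodic initial arc of $d$. Its period is an overlap, so by (B1) its middle third has small image in $\Gamma_t$ for large $t$. That subarc has the same support as $J$, contradicting (1).
\end{proof}

The other germs are detected by small subwords, which are analogous to the primitivity-blocking words supplied by Whitehead's cut vertex lemma. Call a legal path in $\Gamma_B$ \emph{blocking} if each of its lifts to each marking of $B$ covers that marking. This is an internal property.

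\begin{lemma}\label{block}
Let $B$ be a small free factor.
\begin{enumerate}
\item If $\supp d=B$ and $d$ is not simple, then any legal path in $\Gamma_B$ representing $d$ has a small blocking prefix.
\item If an arc $I\subset T_B$ has a small blocking path in its interior, then $\supp I=B$, and $I$ is not an arc of a long marking of $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
If no small prefix is blocking, then by overspill some prefix of long length $s$ lifts to a marking $\Gamma$ without covering it. If $|\Gamma|>2s$, fold until $|\Gamma|=2s$. Were $d$ to lie in a small component, an initial arc would lie in a small proper subgraph, and its support would be smaller than $B$. So $\Gamma$ carries $d$. This proves (1).

In (2), suppose $A=\supp I\neq B$. Attaching loops to $\Gamma_A$ gives a marking of $B$ in which the interior of $I$ lifts to a proper subgraph, a contradiction. The last claim holds because a small path cannot cover a long graph.
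\end{proof}

The next two lemmas treat markings that carry no germ and markings that carry one.

\begin{lemma}\label{nogerm}
Let $\Gamma$ be a long $W$-marking of a small free factor $B$ of rank $r$, and let $E\supset H_0(\Gamma)$ be $r$-closed. If $\Gamma$ carries no germ, then $B$ lies in the span of a finite subset of $E\cap V$.
\end{lemma}

\begin{proof}
Let $J$ be an arc of $\Gamma$ with $A=\supp J\ne B$. We claim that $A\cap W\subset E$. Take a shrinking sequence whose small components are folded, and let $\Theta_t$ be the image of $J$ in the cover of $\Gamma_t$ corresponding to $A$. Two passes of $J$ through a long natural edge differ by an overlap, so they coincide in $\Theta_t$. The finitely many passes through small components have small images by Lemma \ref{product}. Hence $|\Theta_t|\le3|\Gamma_t|+o(\lambda)$.

As in Lemma \ref{cover}(1), the free factors $\pi_1\Theta_t\le A$ now stabilize at a small factor whose tree contains $J$. That factor is $A$. So $A$ has a basis in $H_W(\Gamma_t)$, which lies in $E$ by Lemma \ref{fold}. The claim follows from closedness.

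Given $u\in H_0(\Gamma)$, its loop traces a finite sequence of such arcs $J^1,\dots,J^m$. Put $g_0=1$, and suppose that $g_{k-1}\in E$ takes $o$ to the start of $J^k$. The support $A_k$ of $g_{k-1}^{-1}J^k$ has a basis in $V$, and $A_k\cap W\subset E$. Choose $b_k\in A_k\cap W$ taking $o$ to the end of this arc, and put $g_k=g_{k-1}b_k$. At the end $g_m^{-1}u\in E\cap V$. So $u$ lies in the span of this element and the small bases of the $A_k$.
\end{proof}

\begin{lemma}\label{rigid}
Let $\Gamma,\Gamma'$ be $W$-markings of rank $r$ that carry the same germ $d$, both based at its origin. If an $r$-closed group $E$ contains $H_0(\Gamma')$, then it contains $H_0(\Gamma)$.
\end{lemma}

The argument is related to Handel and Mosher's analysis of filling paths in free splittings; see \cite{HM} for an overview of their theory.

\begin{proof}
Let $B=\supp d$, and let $J$ be an initial arc of $d$ that is an arc of both markings. Choose finitely many overlaps of $J$ that fill $B$. Replace $\Gamma$ by a long fold in which they are folded, and let $e$ be an edge in the middle of a long natural edge, crossed by $J$ away from its ends. Form a graph $\Theta\to\Gamma$ from $J$ by identifying a pair of vertices for each chosen overlap, and identifying the finitely many copies of $e$. The image $P$ of $\pi_1\Theta$ fills $B$, and it is spanned by finitely many overlaps. Replace $\Gamma'$ by a long fold in which all of these are folded. By Lemma \ref{fold}, $H_W(\Gamma')\subset E$.

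Move all base points along $J$ to the start of $e$. If finitely many elements of $H_W(\Gamma')$ fill a free factor $D$, their loops cover the based core of the $D$-cover of $\Gamma'$. So $D$ has a basis in $E$, and $D\cap W\subset E$ if its rank is less than $r$. There are three cases.

Suppose $\Theta-e$ is connected. Then $P=\langle P_1,t\rangle$ and $B=D*\langle t\rangle$, where $D=\pi_1(\Gamma-e)$, the group $P_1\le D$ comes from $\Theta-e$, and $t\in E$ crosses $e$ once. Since $P$ fills $B$, the group $P_1$ fills $D$. So $E$ contains $t$ and $D\cap W$, and hence $H_0(\Gamma)$.

If $e$ separates both $\Theta$ and $\Gamma$, then the two sides of $\Theta$ fill the two sides of $\Gamma$, and we conclude in the same way.

Finally, suppose $e$ separates only $\Theta$. Write $B=D*\langle t\rangle$ with $t\in H_0(\Gamma)$, and $P=\langle P_1,P_2\rangle$ with $P_1\le D$ and $P_2\le tDt^{-1}$. Both $P_i$ are nontrivial, since $P$ fills. No proper free factor system of $D$ carries both $P_1$ and $t^{-1}P_2t$. For otherwise $P$ would be conjugate into a proper free factor of the form $C*\langle t'\rangle$ or $C_1*t'C_2t'^{-1}$, with $t'\in DtD$. Lift the $W$-loops spanning $P_1$ and $P_2$ to the $D$-cover of $\Gamma'$, at the vertices given by the cosets $D$ and $Dt^{-1}$. Both lifts meet the core, and together they cover it. So $D$ has a basis in $E$, and the two vertices are joined by a $W$-path. Its label is an element $\delta t^{-1}\in E$ with $\delta\in D\cap W$. Again $E$ contains $D\cap W$ and $t$.
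\end{proof}

We can now give the criterion.

\begin{proposition}\label{criterion}
Let $f\colon W\to W'$ be an isomorphism of convex groups that fixes $V$ pointwise. Suppose that
\begin{itemize}
\item[(C)] $f(A\cap W)\subset A$ for every free factor $A$ with a basis in $V$;
\item[(S)] every simple $W$-germ is carried by a $W$-marking $\Gamma$ for which $f(H_0(\Gamma))$ spans $\pi_1\Gamma$.
\end{itemize}
Then $f$ takes bases of $F$ to bases of $F$.
\end{proposition}

Given (C), the condition in (S) does not depend on the base vertex of $\Gamma$.

\begin{proof}
We show by induction on $r$ that if $\bar x\subset W$ is a basis of a free factor $B$ of rank $r$, then $f(B\cap W)\subset\langle f(\bar x)\rangle$. For $r=n$ this suffices, because $f$ fixes each $a_i$.

By induction, the group $E=\{u\in W: f(u)\in\langle f(\bar x)\rangle\}$ is $r$-closed. After conjugating by a prefix of $x_1$, we may assume that the rose $\Gamma$ labelled by $\bar x$ is a marking. If $\Gamma_B$ is long, Lemma \ref{fold} gives $B\cap W\subset E$.

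If $\Gamma_B$ is small, then by (C) it is enough to show that $B\subset\langle f(\bar x)\rangle$. This is clear if $\Gamma$ is small. If $\Gamma$ is long and carries no germ, it follows from Lemma \ref{nogerm}. If $\Gamma$ carries a germ, then by Lemma \ref{rigid} the group $E$ contains $H_0$ of the marking supplied by (S) for that germ.
\end{proof}

\section{The proof}\label{pfsec}

Everything now follows from one proposition, which mentions no formulas.

\begin{proposition}\label{shorten}
Let $\bar p,\bar y$ be finite tuples in $U$. Let $W_0$ be the convex hull of $\bar p$, and let $W$ be that of $\bar p,\bar y$. If $W\ne W_0$, there is an isomorphism $f$ from $W$ onto a convex group such that
\begin{enumerate}
\item $f$ fixes $W_0$ pointwise;
\item $f$ and $f^{-1}$ take bases of $F$ to bases of $F$;
\item $|f(\bar y)|<|\bar y|$.
\end{enumerate}
\end{proposition}

The inequality is between integers of $M$, and the gain is allowed to be small.

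\begin{proof}[Proof of Theorem \ref{elementary} and of \textup{($\star$)}]
We show by induction on $k$, for all $\lambda$ at once, that $\Pi_k$ formulas have the same truth value in a convex subgroup as in $F$. For $k=0$ there is nothing to prove. For the inductive step, let $\theta(\bar y,\bar p)$ be a $\Pi_k$ formula with $\bar p\subset U$ that has a solution in $F$. The solutions form an internal set, so there is a shortest one, $\bar y$. It suffices to show that $\bar y$ lies in the convex hull of $\bar p$.

Suppose not. If $\bar y$ is unbounded, replace $\lambda$ by $|\bar y|$, so that $\bar p$ is small and $\bar y$ is long. In either case Proposition \ref{shorten} applies. By induction $\theta(\bar y,\bar p)$ holds in $W$. So $\theta(f(\bar y),\bar p)$ holds in $f(W)$, and by induction again it holds in $F$. This contradicts minimality, and proves the theorem.

Now fix $n$ and any formula $\theta$. Suppose there is no numeral $C$ for which ZC proves the bound in ($\star$). By compactness, some saturated model has a tuple $\bar p$ whose shortest solution has length $\lambda\gg1+|\bar p|$. But $V$ is elementary, so it contains a solution, a contradiction. Hence a search through proofs finds such a $C$. The bound is true, because ZC has a model with the standard integers.
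\end{proof}

We will obtain $f$ from a correction $c$. Call a germ \emph{fixed} if $c$ is trivial on all subarcs of one of its initial arcs. For part (2) of the proposition, it is enough to check the following.
\begin{itemize}
\item[(G1)] The map $f$ is straight.
\item[(G2)] On a generating family, $c(I)\in\supp I$ and $\supp f(I)=\supp I$.
\item[(G3)] Condition (S) holds for $f$ and for $f^{-1}$.
\end{itemize}
Indeed, the image of $I_1I_2\cdots I_m$ is the concatenation of $f(I_1)$, $c(I_1)f(I_2)$, and so on. Working along it, we see from (G2) that an arc lies in $T_A$ exactly when its image does, and that its correction then lies in $A$. This gives (C) in both directions.

Condition (S) holds automatically, in both directions, at a fixed germ. By Lemma \ref{cover}(1) we can use a marking covered by a short initial arc, and $f$ is then the identity on $H_0$. So (G3) holds if, for each germ $d$ that is not fixed, neither $d$ nor $f(d)$ is simple.

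Regard $\bar y$ and $\bar p$ as finite disjoint unions of arcs. A germ of $\bar y$ is \emph{new} if it is not a $W_0$-germ. New germs exist because $W\ne W_0$. We begin with the easiest case, which resembles the untwisting of an annulus in \cite{ABG}. Given a word $z$, an integer $\mu\gg|z|$ and a real $\kappa>0$, there is an additive map $\epsilon$ from $\R$ to the integers of $M$ with
\begin{equation}\label{additive}
\epsilon(r)\,|z|=\kappa r\mu+o(\mu).
\end{equation}
To construct it, send a $\Q$-basis of $\R$ to suitable integers divisible by every finite positive integer.

\begin{proof}[Proof when all new germs are periodic]
Let $z$ be a shortest period of a new germ, and let $L\subset T$ be its axis. Take $\mu=\lambda$ and $\kappa=1/2$ in \eqref{additive}. The arcs in translates of $L$, together with the $W$-arcs containing no germ of such a translate, form a generating family. If $I\subset gL$ has signed length $r$, put $c(I)=gz^{-\epsilon(r)}g^{-1}$. On the other arcs put $c=1$. This is well defined because congruences between subarcs of $L$ are powers of $z$.

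The map $f$ halves the arcs of the first kind and sends each germ to itself. So it is straight, fixes $W_0$, and shortens $\bar y$. All subarcs of $L$ have the same support, which contains $z$. This gives (G2). Periodic germs are not simple, which gives (G3).
\end{proof}

In general we would like to delete a small subword wherever some new germ occurs. This can fail for two reasons. Finitely many relations may force infinitely many deletions, as happens for arcs transverse to a minimal foliation. Or the deletions may destroy a basis. We will see that if every new germ is periodic or obstructed in one of these ways, then $\bar y$ splits into finitely many pieces, and one type of piece can be rewritten as a whole.

\subsection{Proof of Proposition \ref{shorten}}
A finite set of congruences between subarcs of $\bar y$ is a system of partial isometries of a finite union of intervals. Call a germ \emph{dense} if one of its occurrences in $\bar y$ has an infinite orbit under such a system.

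We use Imanishi's theorem \cite[Thm 3.1]{GLP}, in which the isometries are restricted to the interiors of their domains. It says that the complement of some finite set is a finite union of invariant open sets. In each of these, either the orbits are finite of bounded size, or every orbit is dense. An infinite orbit of germs leaves the finite set. It cannot enter an open set of the first kind, since nearby points would have arbitrarily large orbits. So a dense germ occurs in a \emph{minimal component}: an open set $\Omega\subset\bar y$ in which all orbits are dense. Every point of $\Omega$ has a neighbourhood congruent, up to reversal, to a subarc of any given arc of $\Omega$.

Say that $d$ \emph{clings} to $d'$ if every initial arc of $d'$ contains an occurrence of $d$. In particular each germ clings to itself. If a new germ clings to a germ $d'$ of $\bar y$, then $d'$ is new. A new germ is \emph{free} if it is not periodic, is not dense, and clings to no simple germ of $\bar y$. Three cases remain.

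\medskip\noindent\textbf{Case 1: there is a free germ $d$.}
Place $d$ at $o$, and represent it by a legal path $D$ in $\Gamma_B$, where $B=\supp d$. Each occurrence of $d$ is $gd$ for a unique $g\in U$. Choose a vertex to represent each point of $\bar y$ and $\bar p$, so that each subarc has a preferred word. By Lemma \ref{block}, we can also choose a small blocking subword of $\bar y$ at each germ that is not simple.

Choose small integers $a<b$ at which $D$ enters the same oriented natural edge of $\Gamma_B$. There are finitely many such edges, so $a$ and $b-a$ can exceed any given small bound. We require that, at each occurrence $gd$ in $\bar y$, the path $gD$ has joined $\bar y$ by time $a$, and has passed the vertex and the blocking words chosen at that point. Put $v=D_aD_b^{-1}\in B\cap V$. Multiplying $D$ by $v$ deletes its letters between times $a$ and $b$, and leaves a reduced word.

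For a finite set $O$ of occurrences of $d$ in $\bar y$ and a subarc $I$, let $c_O(I)$ be the product, in order along $I$, of the elements $gv^{\pm1}g^{-1}$ over the germs $gd\in O$ of $I$. The sign records the direction of the germ. The corresponding arc $f_O(I)$ is obtained by making finitely many small deletions.

We want the deletions to be recognizable. Choose a germ at $o$ in each congruence class, taking $d$ in its own class. At an interior point of $\bar y$ whose two germs are $g_1e$ and $g_2d$, there is a \emph{label} $\ell=g_1^{-1}g_2\in V$, defined modulo the stabilizer of $e$. A deletion changes $\ell$ to $\ell v$. If $e=d$, a deletion on the other side multiplies the label on the left by $v^{-1}$. So two points can become congruent after different patterns of deletions only if
\[
\ell_1v\in\operatorname{Stab}(e)\,\ell_2,\qquad v^{-1}\ell_1=\ell_2,\qquad
v^{-1}\ell_1=\ell_2v,\qquad\text{or}\qquad v^{-1}\ell_1v=\ell_2
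\]
for some original labels $\ell_1,\ell_2$, where $\ell_1\ne1$ in the last equation. Each of these $\mathfrak c$ conditions confines $v^{-1}$ to a set $\ell\langle z\rangle\ell'$ with $\ell,z,\ell'$ small. But $v^{-1}$ begins with $D_{b-a}$, and the nonperiodic germ $d$ follows the rays $\ell z^{\pm\infty}$ for only a small time. So all the conditions fail if $b-a$ is large.

With this choice, a congruence between subarcs of $f_O(I)$ and $f_O(I')$ matches the deletions in their interiors. Undoing the deletions gives a congruence between the corresponding subarcs of $I$ and $I'$. Thus the following statements hold for all nonempty $O$ and all subarcs of $\bar y$ and $\bar p$.
\begin{enumerate}
\item The length of the word of $I$ changes by less than $\eta\lambda$, for every real $\eta>0$. The total length of $\bar y$ decreases.
\item The correction of $I$ lies in $\supp I$, and is trivial if $d$ does not occur in $I$.
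\item Suppose a germ in the interior of $I$ is not simple and has the same support $A$ as $I$. Then its chosen blocking path in $\Gamma_A$ appears in the image of $I$, at a distance from the ends that is bounded below independently of $O$.
\item If $I,I'$ are not congruent, there is a real $\eta>0$, independent of $O$, such that the words of their images cannot be made equal by trimming at most $\eta\lambda$ letters from each end.
\end{enumerate}
The maps $c_O$ obey the rules for reversal and subdivision. Since $d$ is not dense, any finite set of congruences leaves some nonempty finite $O$ invariant, and $c_O$ respects those congruences. There are at most $\mathfrak c$ congruences between subarcs containing $d$, because such arcs have trivial stabilizers. By saturation there is a correction $c$ satisfying (1)--(4).

By (1) each $f(I)$ is an isometry, so $f$ is straight by (2), (4) and Lemma \ref{straight}. It fixes $W_0$ and shortens $\bar y$. Every simple $W$-germ is fixed, since $d$ clings to none.

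We prove that $\supp f(I)=\supp I$ by induction on the rank of $A=\supp I$. Take an arc in the interior of $I$ with support $A$. If all its germs have smaller support, it is a concatenation of arcs covered by the induction, and we use the remark after (G3). If one of its germs has support $A$ and is simple, that germ is fixed, so $f(I)$ contains an arc of support $A$. If such a germ is not simple, we use (3) and Lemma \ref{block}. This proves (G2).

Finally, let $d'$ be a germ that is not fixed, and hence not simple. Suppose $f(d')$ were simple. By Lemma \ref{cover}(2) it would occur in the interior of each of its initial arcs, and then so would $d'$. By (3), every short initial arc of $f(d')$ would have a small blocking path in its interior, contradicting Lemma \ref{block}. This proves (G3).

\medskip\noindent\textbf{Case 2: no germ is free, and some new germ is simple.}
Let $d$ be a new simple germ whose support $B$ has maximal rank. The following lemma describes the structure around it. We prove it at the end of the section.

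\begin{lemma}\label{structure}
There are an arbitrarily short initial arc $J$ of $d$, a subgroup $G\le B\cap U$, a $G$-invariant subtree $Y\supset J$, and a long marking $\Gamma$ of a subgroup $B_1\le B$, with the following properties. The arc $J$ is an arc of $\Gamma$. The group $G$ contains every element of $U$ that takes a germ of $Y$ with support $B$ to a germ of $Y$. Moreover, one of the following holds.
\begin{itemize}
\item[(a)] We have $B_1=B$ and $G=H_U(\Gamma)$, and $Y$ is the image of the bounded part of $\tilde\Gamma$. A small folded core subgraph $\Delta\subset\Gamma$, possibly empty, embeds in every long fold. The maximal subtrees of $Y$ containing no germ of support $B$ are the images of the lifts of components of $\Delta$, and points with trivial stabilizer in $G$.
\item[(b)] The graph $\Gamma$ is a spine of a compact surface $\Sigma$, and $G=H_0(\Gamma)=\pi_1\Sigma$. The nontrivial point stabilizers in $Y=GJ$ are exactly the boundary subgroups. Every germ of $Y$ has support $B$, and the overlaps of any subarc of $J$ generate $G$.
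\end{itemize}
\end{lemma}

Take $J$ short enough to lie in $\bar y$ and in a marking that carries $d$. Call a germ \emph{active} if it is congruent to a germ of $J$ with support $B$. Call an arc active if it contains an active germ, and \emph{inert} otherwise. By Lemma \ref{cover}, $d$ clings to every active germ. So active germs are new, and they are nonperiodic.

We claim that $\bar y$ is a finite concatenation of inert arcs and translates of subarcs of $J$ or $\bar J$. It suffices to show that a germ $d'$ of $\bar y$ with no inert initial arc occurs in $J$. Such a germ is new and nonperiodic, and it is not free. If it is dense, its minimal component contains a translate of a subarc of $J$, and $d'$ occurs there. Otherwise $d'$ clings to a new simple germ $d''$. A short initial arc of $d''$ then contains an active germ, whose support equals $\supp d''$ by maximality of the rank. By Lemma \ref{cover}, every initial arc of that active germ contains an occurrence of $d''$, and hence of $d'$. This proves the claim. Let $J^0\subset J$ be a subarc giving an active piece of the decomposition.

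Now fold $\Gamma$ one edge at a time. In case (b), put $\Delta=\emptyset$ and fold only at corners where the label of a boundary loop cancels. This keeps the graph a spine of $\Sigma$. It can continue until the graph is small, because the boundary loops cover the spine and their cyclically reduced lengths are small. In both cases every active subarc of $J$ covers some long term of the sequence. In (a) this is Lemma \ref{cover}, and in (b) it follows from (B1), since the overlaps generate $G$.

Choose two small terms $\Gamma^1\to\Gamma^0$ of the sequence, with $\mu=|\Gamma^1|\gg|\Gamma^0|$ and $|\Gamma^0|$ large. By overspill we may assume that $\Delta$ embeds in $\Gamma^0$. A path covering a short long term contains an active germ. So, fixing a word for each inert subarc of $\bar y$ and $\bar p$, we may also assume that
\begin{equation}\label{fresh}
\text{no subword of these words labels a path covering }\Gamma^0.
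\end{equation}

Cut $\Gamma^0$ into finitely many \emph{blocks}, at its natural vertices and at the images of those of $\Gamma^1$. A \emph{relabelling} is a homotopy equivalence $\Gamma^1\to\Gamma^0$ that sends natural edges to legal paths of blocks, and agrees with the folding map on $\Delta$ and near the natural vertices. In case (b) we also require that it send each oriented boundary loop to its original free homotopy class. A relabelling takes legal paths to legal paths. We postpone the proof of the next lemma too.

\begin{lemma}\label{pump}
There is a finite $K$ such that any relabelling using more than $K$ blocks can be replaced by one using fewer. The replacement multiplies the number of times a given natural edge crosses a given block by a factor in $[1/K,1]$.
\end{lemma}

For a path in $\Gamma^1$, or for $\Gamma^1$ itself, let $N$ be the length of the part outside $\Delta$, and let $N'$ be the length of that part after relabelling. Starting with the folding map, apply Lemma \ref{pump} repeatedly, inside $M$. Stop the first time that $N'(J^0)\le N(J^0)/2$ or $N'(\Gamma^1)\le N(\Gamma^1)/2$. This happens because $K|\Gamma^0|=o(\mu)$. The arc $J^0$ contains infinitely many disjoint active arcs, each of which covers $\Gamma^1$. So in either event
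\begin{equation}\label{gain}
N'(J^0)\ge N(J^0)/2K\qquad\text{and}\qquad N(J^0)-N'(J^0)\gg\mu .
\end{equation}

The relabelling induces an automorphism $\alpha$ of $B_1$, and a new map from $\tilde\Gamma^1$ to the Cayley tree that is $\alpha$-equivariant. Each point of $Y$ has a lift to $\tilde\Gamma^1$ reached from the base point by finitely many bounded legal paths. By (B2), two such lifts are a small distance apart. Relabelling lengthens no natural edge, so the new map induces an $\alpha$-equivariant $1$-Lipschitz map $\beta\colon Y\to T$.

This map is injective on $J$. Since $J$ stays legal, we only need that no subarc $I$ collapses. This is clear if $N(I)$ is small. Otherwise $I$ is active, since by (B1) inert subarcs lie in $\Delta$ apart from small ends. Each of $I$ and $J^0$ is then a finite concatenation of inert arcs and $G$-translates of subarcs of the other. So $N(J^0)$ is long, hence $N'(J^0)$ is long, and hence so is $N'(I)$.

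Next choose elements $\phi(x)\in B_1\cap U$, for $x\in Y$, with
\[
\phi(x)x=\beta(x),\qquad \phi(gx)=\alpha(g)\phi(x)g^{-1}\quad(g\in G).
\]
On a lift of a component of $\Delta$, the old and new maps differ by an element of $B_1$, and we use that element on the whole corresponding subtree. At a representative of a free orbit, we use any element moving the old image of a lift to within $O(\mu)$ of its new image. At a point fixed by a boundary element $b$, the old and new images are near the axes of $b$ and $\alpha(b)$, by (B2). There we use an element that conjugates $b$ to $\alpha(b)$, adjusted by a power of $b$.

Put $c([x,x'])=\phi(x)^{-1}\phi(x')$ on subarcs of $J$, and $c=1$ on inert arcs. The two rules agree, because $\phi$ is constant on inert arcs. They respect congruence, because congruences between active subarcs lie in $G$. So $c$ is a correction, and $f$ fixes $W_0$. The first formula holds on all $W$-arcs of $Y$. Placing the start of $J$ at $o$, we see that on $G\cap W$ the map $f$ is $\alpha$ followed by an inner automorphism of $B_1$.

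Consider the finitely many endpoints of the subarcs of $J$ used to decompose $\bar y$. Choose orbit representatives among them. The applications of (B2) at these points involve finitely many small labels that do not depend on $\mu$, and we take $\mu$ larger than their lengths. At each of these points, $\phi$ then moves the old image of the lift to within $O(\mu)$ of the new one. So each piece of $\bar y$ is replaced by a word no longer than its relabelled length plus $O(\mu)$. By \eqref{gain}, $|f(\bar y)|<|\bar y|$.

For (G2), let $I\subset J$ be active. Then $c(I)\in B$ and $f(I)\subset T_B$. Up to conjugacy in $B_1$, the overlaps of $f(I)$ include the images under $\alpha$ of those of $I$. In case (a) these fill $B$, by Lemma \ref{cover}(3). In case (b) they span $B_1$, which fills $B$ by the same lemma. Hence $\supp f(I)=B$.

For the other two conditions, take a shrinking sequence $\Lambda_t$ of markings of $B$ that carry the active germs of $J$ and are covered by $J$. In case (a), use folds of $\Gamma$. Let $f(\Lambda_t)$ be the graph obtained by applying $f$ to the label of each natural edge, and let $B'\le B$ be the span of its loops. Arcs lying over small components of $\Lambda_t$ are inert, so $f(H_W(\Lambda_t))\subset B'$. For large $t$, finitely many elements of $G\cap H_W(\Lambda_t)$ span $B_1$, so $B_1\le B'$. Finitely many loops $h=J_iJ_j^{-1}$ span $B$, and each has $f(h)\in B_1hB_1$. Thus $B'=B$, which is (S) for $f$. It follows that the labels identify $\pi_1f(\Lambda_t)$ with $B$. Moreover $|f(\Lambda_t)|/\lambda\to0$, since $\beta$ is Lipschitz.

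We can now apply Lemma \ref{straight}. Periodic arcs are inert. The image of an active subarc of $J$ has an interior subword covering $\Gamma^0$, so by \eqref{fresh} it is not congruent to an inert subarc of $\bar y$ or $\bar p$. Suppose the images of two active subarcs are congruent. Both have support $B$, so the congruence lies in $B$. Applying (B1) in $f(\Lambda_t)$ shows that the two subarcs are congruent apart from ends whose lengths tend to zero with $t$. So they are congruent, and (G1) holds.

It remains to check (S) for $f^{-1}$. The graph $f(\Lambda_t)$ may have vertices that only one letter leaves. Slide each such vertex along that letter, collapsing any edge that becomes empty, until a marking is reached. This only trims the ends of edges. Any given active germ has an occurrence in the interior of $J$. For large $t$, its image is farther than $|f(\Lambda_t)|$ from the ends of $f(J)$, so the trimmed path still has to pass over it. The new marking therefore carries that image. Its group $H_0$ is $f(H_0(\Lambda_t))$, up to a change of base vertex, and this gives (S). Germs that are not active are fixed, so (G3) holds.

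\medskip\noindent\textbf{Case 3: no new germ is free or simple, and some new germ $d$ is nonperiodic.}
Then $d$ is dense. Let $J$ be an initial arc of an occurrence of $d$, contained in a minimal component $\Omega$, with $B=\supp J=\supp d$. Now call all germs occurring in $J$ \emph{active}, and define inert arcs as before. Every active germ occurs in every subarc of $J$. So active germs are new, nonperiodic and not simple, and every subarc of $J$ has support $B$. By compactness, each small subword of $J$ appears, up to inversion, in the interior of every subarc.

A germ of $\bar y$ with no inert initial arc is new and nonperiodic, hence dense, hence active as in Case 2. So again $\bar y$ is a finite concatenation of inert arcs and translates of subarcs of $J$ or $\bar J$.

Let $P(m)$ be the number of subwords of $J^{\pm1}$ of length $m$. Suppose $m$ is long. Follow the orbit of the midpoint of such a subword until it first comes within $m$ of $\partial\Omega$ or of an endpoint of the domain of one of the partial isometries. Until then the entire subword is carried along, up to inversion. Hence
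\begin{equation}\label{complexity}
P(m)\le Cm
\end{equation}
for a fixed finite $C$. By overspill this also holds for large small $m$. Since $P(m+1)-P(m)\ge-2$, each range $[m,2m]$ contains an even length at which this difference is at most a fixed finite $C'$.

A \emph{turn} is a congruence class of two-sided germs at interior points of $J$. Regard turns as the edges of a graph whose vertices are the classes of active germs. If a germ belongs to $k$ turns, these branch apart near its origin. For all large small $m$, this gives subwords of length $m$ with a total of $k-1$ surplus left extensions. Different branch points and different germs give different subwords once $m$ is large, because the germs are nonperiodic and pairwise incongruent. So the sum of the numbers $k-1$ is at most $C'+2$. Thus there is a finite union $\cT$ of finite components of the graph such that every other component is a single edge with distinct ends. Enlarge $\cT$ to include the end germs of the active pieces of $\bar y$.

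Represent each class $e$ of active germs by a subword $D_e$ of $J^{\pm1}$. Each subarc $I$ has a unique \emph{normal word} $u(I)$ that shares a long prefix with some $D_e$, and whose inverse does too. At a turn $\tau$ we have
\[
u(I_1I_2)=u(I_1)\,\ell_\tau\,u(I_2),
\]
where $\ell_\tau\in V$ depends only on $\tau$.

We will construct a map $\sigma$ on normal words that commutes with inversion and preserves endpoints in $\Gamma_B$. The words $\sigma(u(I))$ will satisfy the displayed identities with new elements $\ell'_\tau\in V$, and $\ell'_\tau=\ell_\tau$ will hold on $\cT$. A germ of a turn outside $\cT$ belongs to no other turn. So by multiplying $\sigma$ at one germ of each such turn by a small path in $\Gamma_B$, we can arrange that $\ell'_\tau=\ell_\tau$ everywhere. We then obtain a correction by setting $c([o,uo])=\sigma(u)u^{-1}$ for normal words, and $c=1$ on inert arcs. It takes values in $B$ on subarcs of $J$.

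Choose a small $\nu$ so large that the following hold. A subword of $J^{\pm1}$ of length $\nu$ determines its path in $\Gamma_B$. It appears in none of the words chosen for the inert subarcs of $\bar y$ and $\bar p$. Some such subword contains a blocking path. Finally, $\nu$ exceeds the lengths of the $\ell_\tau$ and of the cancellations around them for $\tau\in\cT$, and the discrepancies between the active pieces of $\bar y$ and their normal words. This is possible by Corollary \ref{support}, Lemma \ref{block} and overspill.

It suffices that $\sigma$ have the following further properties, where in the first three we ignore small pieces at the ends.
\begin{enumerate}
\item It multiplies lengths by factors between a fixed positive real number and $1$.
\item The word $\sigma(u)$ determines $u$.
\item The subwords of $\sigma(u)^{\pm1}$ of length $\nu$ are exactly those of $J^{\pm1}$.
\item It shortens the normal words of the active pieces of $\bar y$ by amounts $\gg\nu$.
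\end{enumerate}
Indeed, (1)--(3) and Lemma \ref{straight} give (G1). By (3) and Lemma \ref{block}, the image of each subarc of $J$ has support $B$ and contains no simple germ. This gives (G2) and (G3), and (4) shows that $f$ shortens $\bar y$. There are two constructions.

Suppose first that $J$ contains $z^m$, where $m$ is infinite, $|z|\ge\nu$, and $z$ is not a proper power. A \emph{run} is a maximal subword that appears in a power of $z^{\pm1}$. Let $\mu$ be the greatest length of a run in $J$. Then $\mu$ is small and $\mu\gg|z|$. The \emph{size} of a run is the standard part of its length divided by $\mu$. For each real $\eta>0$, only finitely many sizes above $\eta$ appear in $J$. This follows from \eqref{complexity}, since each size accounts for on the order of $\mu$ subwords of length $3\mu$, while each such subword contains $O(1/\eta)$ runs of size above $\eta$.

Choose $\eta\in(0,1)$ that is not the size of a run in $J$. Take it smaller than the size of any run of positive size beginning within $o(\mu)$ of the start of a word $D_e$ with $e\in\cT$. Let $\sigma$ delete $\epsilon(r)$ periods from each run of size $r>\eta$, with $\epsilon$ as in \eqref{additive}. Here we choose $\kappa\in(0,1/2)$ so that $(1-\kappa)r$ is never the size of a run in $J$ when $r>\eta$ is. The shortened runs are then recognizable, which gives (2). Properties (1), (3) and (4) are immediate. The defect $\ell'_\tau$ depends only on a small neighbourhood of the turn. At a turn in $\cT$, the runs on the two sides either stay separate or merge, and when they merge their sizes add. So $\ell'_\tau=\ell_\tau$, by additivity of $\epsilon$ and the choice of $\eta$.

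Suppose now that there is no such $z$. By saturation, the exponents of such words in $J$ have a finite bound. Subwords with period less than $\nu$ have uniformly small length, since no germ of $J$ is periodic. So there is a real $\delta>0$ such that, for large small $\mu$, every subword of length $2\mu$ has least period at least $\delta\mu$.

Let $R_\mu$ be the Rauzy graph of $J$. Its vertices and edges are the subwords of $J^{\pm1}$ of lengths $2\mu$ and $2\mu+1$, up to inversion. An edge joins its prefix to its suffix and is labelled by its middle letter. Each vertex has two sides, and a path is \emph{smooth} if it passes from one side to the other at each vertex. The label of a smooth path is reduced and determines the path, apart from $\mu$ edges at each end. For $\mu\ge\nu$ the graph $R_\mu$ maps to $\Gamma_B$.

A normal word $u$ with end germs $e,e'$ traces a smooth path $\gamma_u$, and
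\[
u=(D_e)_\mu\cdot\operatorname{label}(\gamma_u)\cdot(D_{e'})_\mu^{-1}.
\]
At a turn $\tau$, the path of $u(I_1I_2)$ is homotopic to $\gamma_{u(I_1)}\gamma_\tau\gamma_{u(I_2)}$ for a path $\gamma_\tau$ depending only on $\tau$. The same formula expresses $\ell_\tau$ in terms of $\gamma_\tau$ and the two germs of $\tau$. For $\tau\in\cT$, we can take $\gamma_\tau$ to consist of three smooth paths of length $O(\mu)$.

Consider only radii for which $P(2\mu+1)-P(2\mu)\le C'$. Declare natural the initial vertices of the $D_e$ with $e\in\cT$, and all vertices that do not have exactly one edge on each side. The number of natural edges then has a fixed finite bound, and each has length $O(\mu)$ by \eqref{complexity}. A smooth path takes at least $\delta\mu$ steps to repeat an oriented edge. So a smooth path crossing $k$ natural edges has length comparable to $k\mu$, up to an error $O(\mu)$.

In particular, there are finitely many possibilities for the homeomorphism type of $R_\mu$ together with its sides, its marked vertices and its paths $\gamma_\tau$, $\tau\in\cT$. Among radii of sizes about $4^i\mu_0$, with $\mu_0$ large and $i$ finite, we can therefore find $\mu'<\mu$ of the same type, with $\mu/\mu'$ as large a finite number as we wish. Let $\psi\colon R_\mu\to R_{\mu'}$ be a homeomorphism preserving the data, and put
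\[
\sigma(u)=x_e\cdot\operatorname{label}(\psi\gamma_u)\cdot x_{e'}^{-1}.
\]
Here $x_e=(D_e)_{\mu'}$ for $e\in\cT$. For other $e$, round the image of the initial vertex of $D_e$ to a vertex, and let $x_e$ be a small path in $\Gamma_B$ with the required endpoints. Since $\psi$ preserves the paths $\gamma_\tau$, we have $\ell'_\tau=\ell_\tau$ on $\cT$. If $\mu/\mu'$ is large, lengths are multiplied by factors between a positive constant and $1/2$, which gives (1) and (4). The path $\psi\gamma_u$ is smooth and its interior covers $R_{\mu'}$, which gives (2) and (3). This completes the last case.\qed

\medskip

We now return to the lemmas used in Case 2.

\begin{proof}[Proof of Lemma \ref{structure}]
Among the markings carrying $d$, choose one whose small components give a maximal free factor system. Fold those components completely. Call the result $\Gamma$, and let $\Delta$ be the union of their cores. Every long fold of $\Gamma$ has the same system. So $\Delta$ embeds in it, and its small components consist of $\Delta$ and trees.

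The group $H=H_U(\Gamma)$ is the free product of a finitely generated free group and finitely many \emph{vertex groups} $A\cap U$, one for each component of $\Delta$. We also call their $H$-conjugates vertex groups, and we call the corresponding trees $T_A$ vertex trees. Lemma \ref{fold}, applied with $W=U$ and $E=H$, shows that long folds do not change $H$. Let $Z\subset T$ be the image of the bounded part of $\tilde\Gamma$, and call a germ of $Z$ \emph{full} if its support is $B$. A congruence between full germs lies in $B$, and hence in $H$ by (B1).

An arc of $Z$ with no full germ is a finite concatenation of arcs in vertex trees. To see this, let $I$ be such an arc of $\Gamma$. As in Lemma \ref{cover}(1), its image in a late term of a shrinking sequence becomes small when folded completely. That image misses an initial arc of $d$, so folding it produces a long fold of $\Gamma$. In this fold $I$ lies in a small component, as required.

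We next collapse the arcs with no full germ. Fix a shrinking sequence and an arc $I_0$ of $\Gamma$ containing a full germ. For an arc $I$ of $\Gamma$, let $N_t(I)$ be the length of the part of its path in $\Gamma_t$ outside $\Delta$. Let $m(I)$ be the limit, along a fixed nonprincipal ultrafilter, of the standard parts of $N_t(I)/N_t(I_0)$. Put $m=0$ on vertex trees. By Lemma \ref{cover} we have $N_t(I_0)/|\Gamma_t|\to\infty$, so by (B1) this defines an $H$-invariant additive function on the arcs of $Z$.

An arc with a full germ covers some $\Gamma_t$, in which any other arc crosses finitely many natural edges outside $\Delta$. So $m$ is finite, and it is positive exactly on the arcs with a full germ. It tends to zero on shrinking initial arcs, because full germs occur infinitely often in $I_0$. We obtain an $\R$-tree $\bar Z$ by collapsing the arcs with $m=0$. The fibres of $Z\to\bar Z$ are closed, by Lemma \ref{cover}(2). An element fixing two points of $\bar Z$ fixes the bridge between two fibres, which is nonperiodic. So arc stabilizers in $\bar Z$ are trivial.

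Take the Grushko decomposition $H=H_1*\dots*H_k*F'$ relative to a finite family of subgroups that are elliptic in $\bar Z$, including representatives of the vertex groups. Choose the family so that the decomposition is as coarse as possible. Then every point stabilizer is conjugate into some $H_i$. By Kurosh's theorem each $H_i$ is a free product of finitely many vertex groups and a finitely generated free group. The spans $H_i^*$ of the $H_i$, together with $F'$, span $B$, and their ranks add up to at most that of $B$. So they form a free decomposition of $B$.

Suppose that every $H_i$ is elliptic, and thus is the stabilizer of a fibre. Translate so that this fibre contains $o$. Its arcs are concatenations of arcs in vertex trees. So the last paragraph of the proof of Lemma \ref{nogerm} shows that $H_i^*$ is spanned by finitely many small elements. Thus each $H_i^*$ is small. If $k>0$, join their folded cores by bounded edges and add loops for a basis of $F'$. This gives a marking of $B$ whose bounded loops include $H$. Some occurrence of $d$ lies on the axis of an element of $H$, so this marking carries $d$. By maximality, the $H_i$ are the vertex groups. A nondegenerate fibre is then a single vertex tree, and the other fibres have trivial stabilizers. So (a) holds with $G=H$ and $Y=Z$.

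Suppose instead that some $H_i$ is not elliptic. We use the structure theorem of Rips and Sela, in the relative form proved by Guirardel \cite[Thm 5.1]{Gui}. Let a torsion-free group be finitely generated relative to finitely many elliptic subgroups, and let it act minimally and nontrivially on an $\R$-tree with trivial arc stabilizers. Assume that it does not split freely relative to those subgroups. Then the tree is a graph of actions, whose pieces meet pairwise in at most a point. Each piece is simplicial, or is a line with dense orbits, or is dual to an arational measured foliation on a compact surface whose fundamental group is the stabilizer of the piece.

Apply this to the minimal subtree of $H_i$. A nondegenerate simplicial piece would give a relative free splitting. A line with dense orbits would give a copy of $\Z^2$ that is not elliptic, whereas every such subgroup of $H$ lies in a vertex group. So there is a surface piece $\bar Y$, with stabilizer $G=\pi_1\Sigma$. Its nontrivial point stabilizers are the boundary subgroups. In particular $G$ meets the vertex groups in cyclic groups, so it is free and $\partial\Sigma\ne\emptyset$.

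Each direction of $\bar Y$ at a point $q$ leaves the fibre over $q$ at a definite point. Suppose that two directions are adjacent across an infinite half-leaf. That half-leaf is dense in $\Sigma$, so translates of this pair of directions appear at infinitely many points of one arc. Arcs of $Z$ have finite length, so the two directions leave the fibre at the same point. Such adjacencies connect all the directions at $q$. Therefore $\bar Y$ lifts bijectively and equivariantly to a subtree $Y\subset Z$, all of whose germs are full.

The first return loops to a transverse arc of an arational foliation generate $\pi_1\Sigma$. So $G$ is generated by those overlaps of any given arc of $Y$ that lie in $G$. By minimality of the foliation, each arc of $Y$ is covered by finitely many $G$-translates of any other. Hence the span $B_1$ of $G$ has small core. The free factor that $B_1$ fills is then small, and its tree contains $Y$, so it is $B$. Thus $H_i^*=B$ and $H_i=H$. Distinct $H$-translates of $Y$ therefore share no arc, so $G$ contains every congruence between germs of $Y$.

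We must check that a basis of $G$ is a basis of $B_1$. Take a long fold of $\Gamma$ in which a finite generating set of overlaps of a short arc of $Y$ is folded, and subdivide it at the ends of that arc. Collapsing small components gives a Bass--Serre tree for $H$, in which the $G$-translates of the arc form a subtree. Two edges of this subtree in the same $H$-orbit differ by a congruence between arcs of $Y$, so they are in the same $G$-orbit. Thus $G$ is the fundamental group of a finite graph of cyclic or trivial groups, with trivial edge groups, whose map to the graph of groups of the fold is injective on edges. By the normal form theorem in $M$, the internal free group on the resulting basis embeds in $B$.

Finally, label a one-vertex spine of $\Sigma$ by the corresponding basis of $G$, and conjugate so that it is a marking of $B_1$. The translates of its edges cover $Y$. So some arc of $Y$ is an arc of this marking, and by Lemma \ref{cover} it contains an occurrence of $d$. Translating that occurrence to $d$ gives (b).
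\end{proof}

\begin{proof}[Proof of Lemma \ref{pump}]
It suffices to find a replacement, with some finite $K$, for each relabelling that uses infinitely many blocks. The statement of the lemma is then true for every infinite $K$. Since it is internal, it is true for some finite $K$.

Factor such a relabelling into folds of one block each. In case (b), fold only at corners of boundary loops. This is possible as long as the graph has more blocks than $\Gamma^0$, because in both graphs the boundary loops cross each block exactly twice in total. Let $\Lambda^j$ be the term having $j$ more blocks than $\Gamma^0$, for finite $j$. In it, declare the images of the natural vertices of $\Gamma^1$ to be natural. Each $\Lambda^j$ is a marking, so its natural edges are legal, and it contains $\Delta$.

Record the following data for $\Lambda^j$: its homeomorphism type, relative to $\Delta$ and to the marked vertices; the first and last oriented block of each natural edge; the set of blocks appearing in each natural edge; and, in case (b), the oriented boundary loops. There are finitely many possibilities, so infinitely many $j$ have the same data. By Dickson's lemma, there are $i<j$ among them such that each natural edge of $\Lambda^i$ crosses each block at most as often as the corresponding edge of $\Lambda^j$.

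Let $\psi\colon\Lambda^j\to\Lambda^i$ be a homeomorphism preserving the data. Then
\[
\Gamma^1\longrightarrow\Lambda^j\overset{\psi}{\longrightarrow}\Lambda^i\longrightarrow\Gamma^0
\]
is a relabelling. It uses fewer blocks, since $\Gamma^1$ maps onto $\Lambda^j$ and $i<j$. No crossing number increases. Corresponding natural edges involve the same blocks, so no crossing number drops by a factor greater than the number of blocks in $\Lambda^j$, which is finite.
\end{proof}

\end{document}
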